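\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\Z}{\mathbf Z}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\B}{\mathcal B}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Big pieces, connectivity and caloric measure]{Big pieces, connectivity and caloric measure\\ on parabolic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma\subset\R^{n+1}$ be parabolic Ahlfors-David regular. Bortz, Hoffman, Hofmann, Luna-Garc\'ia and Nystr\"om used two-sided corkscrew conditions to obtain big pieces of Lip(1,1/2) graphs, big pieces of regular Lip(1,1/2) graphs, and the weak-$A_\infty$ property of caloric measure. We give a necessary and sufficient geometric condition for each of the three conclusions. In particular, if $\Sigma$ bounds an open set $\Omega$ with interior corkscrews, then caloric measure is non-degenerate and weak-$A_\infty$ if and only if $\Sigma$ is parabolic uniformly rectifiable and $\Omega$ satisfies a time-directed weak local John condition. No time symmetry is assumed. This is the parabolic form of a theorem of Azzam, Hofmann, Martell, Mourgoglou and Tolsa.
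\end{abstract}
\maketitle

\section{Introduction}

David and Jerison \cite{DJ} proved that an Ahlfors-David regular (ADR) hypersurface which separates two large balls at every location and scale contains big pieces of Lipschitz graphs. They deduced the $A_\infty$ property of harmonic measure in chord arc domains. Both results were later sharpened to characterizations. Big pieces of Lipschitz graphs amount to big projections together with the weak geometric lemma \cite{DS2}; see also \cite{O}. Given interior corkscrews, the weak-$A_\infty$ property of harmonic measure amounts to uniform rectifiability together with a weak local John condition \cite{AHMMT}.

The parabolic David-Jerison theorem is due to Bortz, Hoffman, Hofmann, Luna-Garc\'ia and Nystr\"om \cite{B1}, after \cite{HLN1,NS}. For a parabolic ADR set $\Sigma$ they prove three implications. A weak time-synchronized two cube condition gives big pieces of Lip(1,1/2) graphs. Parabolic uniform rectifiability and two-sided corkscrews give big pieces of regular graphs. If, in addition, $\Sigma=\partial\Omega$ is time-symmetric ADR and the corkscrews lie inside and outside $\Omega$, then caloric measure is weak-$A_\infty$. The corkscrew hypotheses force $\Sigma$ to disconnect space-time, which none of the conclusions requires.

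We replace all three implications by equivalences. Here are informal statements, in which $\Sigma$ is always parabolic ADR. The precise ones are in Section \ref{s3}.

\begin{enumerate}
\item[\underline{Theorem 1}:] {\it $\Sigma$ contains big pieces of Lip$(1,1/2)$ graphs if and only if it has big projections and lies, at most locations and scales, near a plane moving parallel to itself.}
\smallskip
\item[\underline{Theorem 2}:] {\it $\Sigma$ contains big pieces of regular Lip$(1,1/2)$ graphs if and only if it is parabolic uniformly rectifiable and has big projections.}
\smallskip
\item[\underline{Theorem 3}:] {\it Let $\Sigma=\partial\Omega$, where $\Omega$ has interior corkscrews. Caloric measure is non-degenerate and weak-$A_\infty$ if and only if $\Sigma$ is parabolic uniformly rectifiable and $\Omega$ satisfies the weak local John condition.}
\smallskip
\item[\underline{Corollary 1}:] {\it If $\Sigma$ is also time-backward ADR, these two geometric conditions characterize the solvability of the $L^p$ Dirichlet problem for the heat equation for some $p<\infty$.}
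\end{enumerate}

We also answer a question raised in the introduction of \cite{B1}: two-sided corkscrews alone do not give big pieces of Lip(1,1/2) graphs. They do so exactly when the projections of $\Sigma$ onto the time axis are big.

Theorem 3 is the main result. A parabolic version of \cite{AHMMT} is listed as an open problem in \cite{B3}. The best earlier sufficient conditions known to us are those of \cite{B1,GH,NS}, all of which pass through interior big pieces of graph domains. The necessity of parabolic uniform rectifiability was proved by Bortz, Hofmann, Martell and Nystr\"om for graphs \cite{BHMN1} and for time-symmetric ADR boundaries \cite{BHMN2}. Bortz, Hidalgo-Palencia, Hofmann and Warta \cite{BHHW} derive it from a corona decomposition of caloric measure, under a time-symmetric capacity density condition. What is new in Theorem 3 is the sufficiency of the weak local John condition, its necessity, and the absence of any thickness assumption forward in time.

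Theorems 1 and 2 adapt the method of Jones \cite{J} and David and Semmes \cite{DS2}. Moving planes are needed because a Lip(1,1/2) graph need not be flat at any scale; see \cite[Example 8.1]{Ma}. The sufficiency in Theorem 3 is an induction on a corona decomposition, as in \cite{AHMMT}, but we propagate a lower bound for caloric measure and construct no chord arc subdomains.

The necessity of connectivity is proved in \cite{AHMMT} with the Alt-Caffarelli-Friedman formula. Our argument is different. With high probability, a Brownian path that approaches a non-flat part of $\Sigma$ is absorbed nearby. Everywhere else the path can be pushed away from $\Sigma$ by a flow of the kind introduced by Grove and Shiohama \cite{GS}.

For rectifiability we use the near linearity of the Green function, as in \cite{HLMN,BHMN2}, and a square function estimate of the type proved in \cite{BHMN1}. From these we bound the $\beta$-numbers directly.

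As in the proofs in \cite{B1}, we work with unbounded sets. We do not address the further characterization in \cite{AHMMT} by chord arc subdomains.

Section \ref{s2} contains definitions and quoted results, and Section \ref{s3} the main statements. The results on big pieces are proved in Section \ref{s4}. Section \ref{s5} collects lemmas on paths and caloric measure, and Sections \ref{s6}--\ref{s8} prove Theorem 3. Section \ref{s9} gives two examples.

\section{Preliminaries and geometrical notions}\label{s2}

Let $n\ge1$ and $d=n+1$. For $\X=(X,t)\in\R^n\times\R$ put $t(\X)=t$ and $\|\X\|=|X|+|t|^{1/2}$. A bold letter denotes a point and the plain letter its spatial part. Balls and distances refer to this metric, also in $\R^{n-1}\times\R$. The operators $\nabla$ and $\Delta_X$ act in space. For a unit vector $e\in\R^n$, $\pi_e$ is the orthogonal projection onto $e^\perp\times\R$. We write $|\cdot|$ for Lebesgue outer measure. Implicit constants depend only on $n$, the constants in the hypotheses, and parameters already fixed.

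\subsection{Parabolic Ahlfors-David regular sets}

\begin{definition}{\bf (ADR).} Let $\Sigma$ be closed and non-empty, let $\sigma$ be the restriction to $\Sigma$ of $d$-dimensional parabolic Hausdorff measure, and let $\Delta(\x,r)=\Sigma\cap B(\x,r)$. The set $\Sigma$ is \emph{ADR} if $M^{-1}r^d\le\sigma(\Delta(\x,r))\le Mr^d$ for all $\x\in\Sigma$ and $r>0$. It is \emph{time-backward ADR} if the lower bound also holds for $\Delta(\x,r)\cap\{t<t(\x)\}$.
\end{definition}

From now on $\Sigma$ is ADR and $\delta=\dist(\cdot,\Sigma)$. We fix dyadic cubes on $\Sigma$ \cite{Ch}, with sizes $\ell(Q)\in2^{\mathbb Z}$ and centers $\x_Q$, indexed so that $\Delta(\x_Q,c\ell(Q))\subset Q$ and $\operatorname{diam}Q\le\ell(Q)$. Between cubes, $Q\subset R$ means that $Q$ descends from $R$. We write $\ell=\ell(Q)$ when $Q$ is understood. A family $\B$ is \emph{Carleson} if $\sum_{Q\in\B,\,Q\subset R}\sigma(Q)\le C\sigma(R)$ for every cube $R$.

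\begin{lemma}\label{carl}
Let $\B$ be Carleson and $K\ge1$.
\begin{enumerate}
\item[(i)] The cubes $Q$ within distance $K\ell(Q)$ of some $R\in\B$ with $K^{-1}\le\ell(R)/\ell(Q)\le K$ form a Carleson family.
\item[(ii)] The points lying in more than $N$ cubes $Q\in\B$ with $Q\subset R$ have measure at most $Ce^{-cN}\sigma(R)$.
\item[(iii)] Let $a_Q\ge0$. Suppose each cube $R$ contains a set $F$ with $\sigma(F)\gtrsim\sigma(R)$ and $\sum_{Q\subset R,\,Q\cap F\ne\emptyset}a_Q\sigma(Q)\lesssim\sigma(R)$. Then $\sum_{Q\subset R}a_Q\sigma(Q)\lesssim\sigma(R)$ for all $R$.
\item[(iv)] Let $F\subset\Sigma$. The cubes $Q$ with $\dist(Q,F)\le K\ell$, for which some point of $\Delta(\x_Q,K\ell)$ is at distance at least $\ell/K$ from $F$, form a Carleson family.
\end{enumerate}
\end{lemma}

Parts (i)--(iii) are standard; see \cite[Lemmas I.3.27 and IV.1.12]{DS1} and the John-Nirenberg inequality. In (iv), each such cube is near a surface ball of radius $\ell/(2K)$ on which $\dist(\cdot,F)\approx\ell$, and these balls have bounded overlap.

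\subsection{Parabolic uniform rectifiability}

A function $\psi$ on $\R^{n-1}\times\R$ is \emph{Lip$(1,1/2)$} if it is Lipschitz for $\|\cdot\|$. It is \emph{regular} if, in addition, $D^t_{1/2}\psi$ belongs to parabolic BMO. A \emph{graph} is a set $\{x_n=\psi(x,t)\}$, after a spatial rotation. In such coordinates $\pi=\pi_{e_n}$.

\begin{definition}{\bf (Uniform rectifiability and flatness).} Put
\[\beta(Q)^2=\inf_P\ell^{-d-2}\int_{\Delta(\x_Q,3\ell)}\dist(\cdot,P)^2\,d\sigma,\]
where $P$ runs over hyperplanes parallel to the $t$-axis. The set $\Sigma$ is \emph{parabolic uniformly rectifiable} (p-UR) if $\sum_{Q\subset R}\beta(Q)^2\sigma(Q)\le C\sigma(R)$ for all $R$. A cube $Q$ is \emph{$\ep$-flat} if for some unit $\nu\in\R^n$
\begin{equation}\label{flat}
\bigl|\delta-|p|\bigr|\le\ep\ell\quad\text{on }B(\x_Q,100\ell),\qquad p(\Z):=(Z-x_Q)\cdot\nu.
\end{equation}
The \emph{bilateral weak geometric lemma} (BWGL) holds if, for every $\ep>0$, the cubes that are not $\ep$-flat form a Carleson family.
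\end{definition}

\begin{theorem}[Bilateral corona decomposition, {\cite[Section 3]{B3}}]\label{corona}
Let $\Sigma$ be p-UR and $\eta>0$. Apart from a Carleson family, the cubes split into disjoint regimes $S$ with the following properties. Each $S$ has a top cube containing its other members, and contains every cube between a member and the top. The tops form a Carleson family. Each $S$ has a regular graph $\Gamma_S$, with Lipschitz constant at most $\eta$ and uniformly bounded BMO constant. For $Q\in S$, the part in $B(\x_Q,\ell/\eta)$ of each of $\Sigma$ and $\Gamma_S$ is within distance $\eta\ell$ of the other set.
\end{theorem}

The cubes in the regimes are $C\eta$-flat, so p-UR implies the BWGL. We shall lift graphs by a regularized distance, as is done in \cite{B4}.

\begin{lemma}\label{reg}
If $g\ge0$ is $1$-Lipschitz on $\R^{n-1}\times\R$, there is a regular function $\tilde g$, with constants depending only on $n$, such that $g\le\tilde g\le3g$.
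\end{lemma}

\begin{proof}
Take a Whitney partition of unity $\{\phi_i\}$ on $\{g>0\}$, supported in balls $B(\z_i,g(\z_i)/10)$, and put $\tilde g=2\sum g(\z_i)\phi_i$. Then $g\le\tilde g\le3g$ and $|\nabla^k\partial_t^m\tilde g|\lesssim g^{1-k-2m}$. In particular $\tilde g$ is Lipschitz. Let
\[b(\z,r)^2=\inf_Ar^{-d-2}\int_{B(\z,r)}|\tilde g-A|^2,\]
with $A$ affine in space and independent of time. Regularity is equivalent to the Carleson condition for $b^2\,d\z\,dr/r$; see \cite{HLN1,HLN2} and \cite[Section 2]{BHS}. If $r<g(\z)/4$, then $b\lesssim r/g(\z)$. Otherwise, taking $A=0$, we have $b^2\lesssim r^{-d-2}\int_{B(\z,r)}g^21_{\{g\le5r\}}$. Fubini's theorem gives the Carleson condition.
\end{proof}

\subsection{Big pieces, projections and corkscrews}

\begin{definition}{\bf (Big pieces and big projections).} The set $\Sigma$ contains \emph{big pieces} of Lip(1,1/2) graphs, or of regular graphs, if each $\Delta(\x,r)$ meets such a graph, with uniform constants, in measure at least $cr^d$. It has \emph{big projections} if each $\Delta(\x,r)$ satisfies $|\pi_e\Delta(\x,r)|\ge cr^d$ for some $e$.
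\end{definition}

\begin{definition}{\bf (Moving planes).} A cube $Q$ is \emph{$(b,\ep)$-thin} if there are a unit $\nu\in\R^n$ and a function $g$ with $|g(t)-g(s)|\le b|t-s|^{1/2}$ such that $|X\cdot\nu-g(t)|\le\ep\ell$ on $\Delta(\x_Q,4\ell)$. The \emph{weak geometric lemma for moving planes} holds if there is $b$ such that, for every $\ep>0$, the cubes that are not $(b,\ep)$-thin form a Carleson family.
\end{definition}

\begin{definition}{\bf (Corkscrews).} Let $C_r(X,t)=\{(Y,s):|y_i-x_i|<r,\ |s-t|<r^2\}$. The set $\Sigma$ has \emph{two-sided corkscrews} if each $C_r(\x)$, $\x\in\Sigma$, contains two cubes $C_{\gamma_0r}(\X_1)$ and $C_{\gamma_0r}(\X_2)$ lying in different components of $\R^{n+1}\setminus\Sigma$. The \emph{weak time-synchronized two cube condition} asks also that $t(\X_1)=t(\X_2)$. An open set $\Omega$ with boundary $\Sigma$ has \emph{interior corkscrews} if each $B(\x,r)$, $\x\in\Sigma$, contains a point of $\Omega$ with $\delta\ge cr$.
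\end{definition}

\subsection{The weak local John condition}

\begin{definition}{\bf (Carrots).} Let $\Lambda\ge1$. A \emph{$\Lambda$-carrot} from $\y\in\Sigma$ to $\X\notin\Sigma$ is a curve
\[\gamma(\rho)=(\xi(\rho),\,t(\y)+\rho^2),\qquad0\le\rho\le r,\]
from $\y$ to $\X$ such that $\xi$ is $\Lambda$-Lipschitz and $\delta(\gamma(\rho))\ge\rho/\Lambda$. Let $A_\Lambda(\X)$ be the set of $\y$ for which such a curve exists. An open set $\Omega$ with boundary $\Sigma$ satisfies the \emph{weak local John condition} if for some $\Lambda$
\[\sigma(A_\Lambda(\X))\ge\Lambda^{-1}\delta(\X)^d\qquad\text{for all }\X\in\Omega.\]
\end{definition}

Here $\delta(\X)/(2\Lambda)\le r\le\Lambda\delta(\X)$. By the Arzel\`a-Ascoli theorem, $A_\Lambda(\X)$ is a compact subset of $\overline B(\X,2\Lambda^2\delta(\X))$.

\subsection{Caloric measure}

Under $\PP^\X$, let $W_s=(X+\sqrt2\,b_s,\,t-s)$, where $b$ is standard Brownian motion. Put
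\[\tau=\inf\{s\ge0:W_s\in\Sigma\},\qquad\omega^\X(E)=\PP^\X(\tau<\infty,\ W_\tau\in E).\]
The function $\X\mapsto\omega^\X(E)$ is caloric off $\Sigma$. If $\Sigma=\partial\Omega$ and $\X\in\Omega$, then $\omega^\X$ is the caloric measure of $\Omega$ \cite{Do}.

\begin{definition}{\bf (Conditions on caloric measure).} With uniform constants, and for all $\X\in\Omega$ and Borel $E\subset\Sigma$, we say that $\omega$ is
\begin{itemize}
\item \emph{non-degenerate} if $\omega^\X(B(\X,K_0\delta(\X)))\ge1/K_0$;
\item \emph{ample} if $\omega^\X(B(\X,K_0\delta(\X))\setminus E)\ge1/K_0$ whenever $\sigma(E)\le\delta(\X)^d/K_0$;
\item \emph{weak-$A_\infty$} if $\omega^\X(E)\le C(\sigma(E)/r^d)^\alpha\,\omega^\X(\Delta(\x,2r))$ whenever $\x\in\Sigma$, $E\subset\Delta(\x,r)$ and $\X\notin B(\x,4r)$.
\end{itemize}
\end{definition}

The last condition is equivalent to the weak reverse H\"older inequality in \cite[Theorem 3.6]{B1}. If $\Sigma$ is time-backward ADR, then $\omega$ is automatically non-degenerate, and weak-$A_\infty$ is equivalent to solvability of the $L^p$ Dirichlet problem for some $p<\infty$; see \cite{GH} and the remark after \cite[Theorem 3.6]{B1}.

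We use the following form of the Lewis-Murray $A_\infty$ theorem \cite{LM}; see also \cite[Theorem 3.7]{B1}.

\begin{theorem}\label{LM}
Let $D$ be the region above a regular graph. Let $\z\in\R^{n-1}\times\R$, and let $\mathbf P$ be the point at height $r$ above the graph with $\pi\mathbf P=\z+(0,900r^2)$. If $G\subset\partial D$ is Borel, $\pi G\subset B(\z,3r)$ and $|\pi G|\ge\theta r^d$, then $\omega_D^{\mathbf P}(G)\ge c$. Here $c>0$ depends only on $n$, $\theta$ and the constants of the graph.
\end{theorem}

\section{Statement of main results}\label{s3}

Throughout, $\Sigma$ is ADR. All implications are quantitative.

\begin{theorem}\label{T1}
The set $\Sigma$ contains big pieces of Lip$(1,1/2)$ graphs if and only if it has big projections and satisfies the weak geometric lemma for moving planes.
\end{theorem}

\begin{theorem}\label{T2}
The set $\Sigma$ contains big pieces of regular graphs if and only if it is p-UR and has big projections.
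\end{theorem}

\begin{proposition}\label{P1}
If $\Sigma$ has two-sided corkscrews, the following are equivalent.
\begin{enumerate}
\item[(a)] $\Sigma$ contains big pieces of Lip$(1,1/2)$ graphs.
\item[(b)] $|t(\Delta(\x,r))|\ge cr^2$ for all $\x\in\Sigma$ and $r>0$.
\item[(c)] $\Sigma$ satisfies the weak time-synchronized two cube condition.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{T3}
Let $\Omega$ be an open set with boundary $\Sigma$ and with interior corkscrews. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Sigma$ is p-UR and $\Omega$ satisfies the weak local John condition.
\item[(b)] Caloric measure is non-degenerate and weak-$A_\infty$.
\item[(c)] Caloric measure is ample.
\end{enumerate}
The implications {\rm(a)}$\Rightarrow${\rm(c)}$\Leftrightarrow${\rm(b)} hold without the corkscrew condition.
\end{theorem}

The results of \cite{GH} quoted above now give the following.

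\begin{corollary}
Let $\Omega$ have interior corkscrews and a time-backward ADR boundary. The $L^p$ Dirichlet problem for the heat equation is solvable in $\Omega$ for some $p<\infty$ if and only if $\partial\Omega$ is p-UR and $\Omega$ satisfies the weak local John condition.
\end{corollary}

\section{Proof of the geometric theorems}\label{s4}

\subsection{Proof of Theorem \ref{T1}}

\emph{Sufficiency.} Fix a cube $Q_0$ and choose $\pi=\pi_e$ with $|\pi Q_0|\ge\theta\sigma(Q_0)$, where $\theta>0$ is uniform. Remove all subcubes with $|\pi Q|\le\theta\sigma(Q)/2$. The remaining set $F$ has $|\pi F|\ge\theta\sigma(Q_0)/2$, so $\sigma(F)\gtrsim\sigma(Q_0)$.

Let $Q\subset Q_0$ meet $F$ and be $(b,\ep)$-thin. If $|e\cdot\nu|\le1/2$, each time slice of $\pi Q$ lies in a slab of width $C(\ep+|e\cdot\nu|)\ell$. Hence $\theta\lesssim\ep+|e\cdot\nu|$. So in all cases $|e\cdot\nu|\ge c_1=c_1(n,M,\theta)$ if $\ep$ is small. Fix such an $\ep\le c_1/4$. For $\x\in Q$ and $\y\in\Sigma$ with $\ell<\|\x-\y\|\le2\ell$, thinness gives
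\[c_1|(x-y)\cdot e|\le2\ep\ell+(1+b)\|\pi\x-\pi\y\|,\]
and therefore
\begin{equation}\label{bilip}
\|\x-\y\|\le C\|\pi\x-\pi\y\|.
\end{equation}

Call two distinct cubes of size $\ell$ \emph{neighbors} if their distance is at most $2\ell$. Let $\B$ consist of the subcubes of $Q_0$ that are not thin or have a neighbor that is not thin. By Lemma \ref{carl}, there is a uniform $N$ such that the points of $F$ lying in at most $N$ cubes of $\B$ form a set $F'$ with $\sigma(F')\ge\sigma(F)/2$.

Give all cubes independent labels, uniform in $[0,1]$. Keep $\x\in F'$ if each cube of $\B$ containing $\x$ has a larger label than all its neighbors. This has probability at least $C^{-N}$. So for some labelling the kept set has measure $\gtrsim\sigma(Q_0)$.

Given distinct kept points, choose a dyadic $\ell$ with $\ell<\|\x-\y\|\le2\ell$. The cubes of size $\ell$ containing them are neighbors, so they cannot both belong to $\B$. Thus both are thin, and \eqref{bilip} holds. By McShane's extension theorem, the kept set lies in a Lip(1,1/2) graph.

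\emph{Necessity.} Big projections are immediate. Fix $Q_0$ and a graph $\Gamma=\{x_n=\psi\}$, with constant $b$, such that $F=Q_0\cap\Gamma$ has $\sigma(F)\gtrsim\sigma(Q_0)$. Let $\psi_s$ be a smooth parabolic mollification at scale $s$. Put
\[G_s=\nabla\psi_s,\qquad q(\z,s)=s|\nabla G_s(\z)|+s^2|\partial_tG_s(\z)|.\]
Since $\nabla\psi$ is bounded, $q^2\,d\z\,ds/s$ is a Carleson measure by Littlewood-Paley theory. Also $q$ is locally $C/s$-Lipschitz in $\z$ and $s$.

Let $0<\kappa<1$, and consider cubes $Q\subset Q_0$ meeting $F$. If $q(\cdot,\kappa\ell)>\kappa^3$ somewhere in $B(\pi\x_Q,20\ell)$, the Carleson measure of $B(\pi\x_Q,21\ell)\times(\kappa\ell/2,2\kappa\ell)$ is at least $c(\kappa)\ell^d$. These sets have bounded overlap because $\pi$ is bi-Lipschitz on $\Gamma$. So such cubes have total measure at most $C(\kappa)\sigma(Q_0)$. By Lemma \ref{carl}(iv), so do the cubes with $\dist(\cdot,F)\ge\kappa\ell$ somewhere on $\Delta(\x_Q,4\ell)$.

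For any other $Q$, the function $G_{\kappa\ell}$ is within $C\kappa$ of a constant $A$ on $B(\pi\x_Q,10\ell)$. Write $\pi\x_Q=(x_0,t_0)$. As $|\psi-\psi_{\kappa\ell}|\lesssim\kappa\ell$, we get
\[|\psi(x,t)-\psi(x_0,t)-A\cdot(x-x_0)|\le C\kappa\ell\quad\text{on }B(\pi\x_Q,5\ell).\]
Hence $Q$ is $(b,C\kappa)$-thin. Lemma \ref{carl}(iii) completes the proof.\qed

\subsection{Proof of Theorem \ref{T2}}

A set with big pieces of regular graphs has big projections, and it is p-UR by \cite{B2}; see \cite[Theorem 1.2]{B3}. Conversely, a p-UR set satisfies the BWGL, and hence the weak geometric lemma for moving planes with $b=0$. Theorem \ref{T1} then gives big pieces of Lip(1,1/2) graphs. A p-UR set with big pieces of Lip(1,1/2) graphs has big pieces of regular graphs. This is what the proof of \cite[Theorem 3.5]{B1} shows, since corkscrews serve there only to supply the initial graph.\qed

\subsection{Proof of Proposition \ref{P1}}

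Clearly (a) implies (b), and (c) implies (a) by \cite[Theorem 3.4]{B1}. Assume (b). Suppose that $C_{2r}(\x)$ contains no synchronized pair of cubes of length at least $\kappa r$ in different components. Let $T=t(\Sigma\cap C_r(\x))$.

Take $\y\in\Sigma\cap C_r(\x)$ and $2\kappa r/\gamma_0^2\le\rho\le r$. Let $C'\subset C_\rho(\y)$ be a corkscrew cube, centered at time $t'$. Suppose some $\z\in\Sigma\cap C_r(\x)$ has $|t(\z)-t'|<(\gamma_0\rho)^2/4$. One of the two corkscrew cubes in $C_{\gamma_0\rho/2}(\z)$ lies in a different component from $C'$, and $C'$ contains a spatial translate of it. This is a forbidden pair.

Thus, for $\rho$ in this range, every interval of radius $\rho^2$ centered on $T$ contains an interval of length $\gamma_0^2\rho^2/2$ disjoint from $T$. Iterating over about $\log(1/\kappa)$ scales gives $|T|\le C\kappa^cr^2$. By (b), $\kappa$ is bounded below.\qed

\section{Paths and caloric measure}\label{s5}

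\subsection{Two lemmas on paths}

A continuous path is \emph{monotone} if its time coordinate is non-decreasing.

\begin{lemma}\label{straight}
Suppose a monotone path from $\Z_1$ to $\Z_2$ has diameter at most $Lr$ and lies in $\{\delta\ge r/L\}$, and that $t(\Z_2)-t(\Z_1)\ge r^2/L$, where $L\geq 1$. Then the two points are joined by a curve $(\xi(t),t)$ in $\{\delta\ge r/(2L)\}$ with $|\xi'|\le C(L)/r$. Consequently $v(\Z_1)\le C(L)v(\Z_2)$ for every non-negative $v$ that is caloric off $\Sigma$.
\end{lemma}

\begin{proof}
Let $a=r/(10L)$, and cut the path into arcs of duration between $a^2/2$ and $a^2$. The spatial trace of an arc is connected and has diameter at most $Lr$. Using a maximal $a$-separated subset of the trace, join its endpoints by a polygon with vertices on the trace and at most $C(L)$ edges, each of length at most $3a$. Traverse the polygon at constant speed during the time interval of the arc. The new curve stays within $4a$ of the old one. The last assertion follows by iterating the parabolic Harnack inequality.
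\end{proof}

Call $\Z\notin\Sigma$ \emph{non-critical} if there is a unit $\nu\in\R^n$ such that $(Z-y)\cdot\nu>\delta(\Z)/2$ for every $\y\in\Sigma$ nearest to $\Z$. Otherwise $\Z$ is \emph{critical}. Let $Q(\Z)$ be a cube containing a nearest point, with $\ell/2<\delta(\Z)\le\ell$. Then
\begin{equation}\label{BQ}
\overline B(\Z,2\delta(\Z))\subset B_{Q(\Z)},\qquad\text{where }B_Q:=\overline B(\x_Q,4\ell(Q)).
\end{equation}
If $Q(\Z)$ is $\frac1{10}$-flat, then $\Z$ is non-critical. Indeed, for the correct sign of $\nu$ in \eqref{flat}, every nearest point satisfies $(Z-y)\cdot\nu\ge\delta(\Z)-\ell/5$.

\begin{lemma}\label{push}
Let $w:I\to\R^{n+1}\setminus\Sigma$ and $h:I\to(0,\infty)$ be continuous on an interval $I$. Suppose there are no $s\in I$ and critical $\Z$ with
\begin{equation}\label{near}
\delta(\Z)\le h(s),\qquad\|\Z-w(s)\|\le2\delta(\Z).
\end{equation}
Then there is a continuous $w^*$ on $I$ with
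\[t(w^*)=t(w),\qquad\|w^*-w\|\le(h-\delta(w))_+,\qquad\delta(w^*)\ge h/2.\]
\end{lemma}

\begin{proof}
By compactness, a vector $\nu$ that works at a non-critical point also works nearby. A partition of unity gives a smooth spatial field $V$ on the open set of non-critical points, with $|V|\le1$ and $(Z-y)\cdot V(\Z)>\delta(\Z)/2$ for all nearest $\y$.

Along an integral curve, $\delta$ is $1$-Lipschitz. At a point of differentiability it is touched from above by the distance to a nearest point $\y$. Its derivative there is thus $(Z-y)\cdot V/|Z-y|\ge1/2$.

Define $w^*(s)$ by flowing from $w(s)$ for time $(h(s)-\delta(w(s)))_+$. If this time is positive, the points reached satisfy \eqref{near} and $\delta\ge\delta(w(s))$. These conditions define a compact set of non-critical points, so the flow exists. The stated bounds follow from the bounds on the derivative of $\delta$. Continuity follows from continuous dependence on the initial point and, where the flow time vanishes, from the bound on $\|w^*-w\|$.
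\end{proof}

\subsection{Ampleness}

\begin{lemma}\label{hit}
Let $\omega$ be non-degenerate and $\X\in\Omega$.
\begin{enumerate}
\item[(i)] If $\x\in\Sigma$ and $T$ is the first time that $W$ is in $\overline B(\x,r)$, then
\[\PP^\X(T<\tau)\le K_0\,\omega^\X(B(\x,(K_0+1)r)).\]
\item[(ii)] $\PP^\X(\sup_{s<\tau}\|W_s-\X\|\ge L\delta(\X))\le CL^{-c}$. In particular $\tau<\infty$ almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the strong Markov property at $T$. For (ii), absorption in $B(\X,K_0\delta(\X))$ takes time at most $K_0^2\delta(\X)^2$. Hence, for large $K_1$, the process leaves $B(\X,K_1\delta(\X))$ before $\tau$ with probability at most $1-1/(2K_0)$. When it does, $\delta\le(K_1+1)\delta(\X)$. Now iterate.
\end{proof}

The next result is due to Bennewitz and Lewis \cite{BL} for harmonic measure, and to Genschaw and Hofmann \cite{GH} for time-backward ADR boundaries. We need it without that assumption.

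\begin{proposition}\label{ample}
Caloric measure is ample if and only if it is non-degenerate and weak-$A_\infty$. In that case, for $\X\in\Omega$ and Borel $E\subset\Sigma$,
\begin{equation}\label{power}
\omega^\X(E)\le C\bigl(\sigma(E)/\dist(\X,E)^d\bigr)^\alpha.
\end{equation}
\end{proposition}

\begin{proof}
Non-degeneracy and weak-$A_\infty$ give ampleness on covering $\Sigma\cap B(\X,K_0\delta(\X))$ by boundedly many surface balls of radius $\delta(\X)/4$.

Assume ampleness, which includes non-degeneracy. In \eqref{power} we may take $E$ relatively open and non-empty. Put $m(\Z)=\sup_{r>0}r^{-d}\sigma(E\cap B(\Z,r))$. This function is lower semicontinuous and at least $1/M$ on $E$. Moreover
\begin{equation}\label{mm}
m(\Z)\le\bigl(1+\|\Z-\Y\|/\delta(\Z)\bigr)^dm(\Y)\qquad(\Z\notin\Sigma,\ \Y\in\R^{n+1}),
\end{equation}
so $m$ is continuous off $\Sigma$.

Let $\lambda=m(\X)$ and $E'=\Sigma\cap\{m>A\lambda\}$, where $A>(K_0+1)^d$. On $B(\X,K_0\delta(\X))$, radii $r\ge\delta(\X)$ contribute at most $(K_0+1)^d\lambda$ to $m$. The weak $(1,1)$ inequality therefore gives
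\[\sigma\bigl(E'\cap B(\X,K_0\delta(\X))\bigr)\lesssim\frac{\sigma(E\cap B(\X,(K_0+1)\delta(\X)))}{A\lambda}\lesssim\frac{\delta(\X)^d}A.\]
Fix $A$ so large that ampleness yields $\omega^\X(E')\le1-1/K_0$. By \eqref{mm} and Lemma \ref{hit}(ii), there is $L>1$ such that $\omega^\Z(E')\ge1-1/(2K_0)$ whenever $\Z\in\Omega$ and $m(\Z)=L\lambda$. So $m(W)$ reaches $L\lambda$ before $\tau$ with probability at most
\[\frac{1-1/K_0}{1-1/(2K_0)}<1.\]
A path ending in $E$ passes through every level $L^j\lambda<1/M$ before $\tau$. Iteration gives $\omega^\X(E)\lesssim\lambda^\alpha$, and \eqref{power} follows.

Finally, cover $\Delta(\x,r)$ by boundedly many balls $B(\x_i,\rho)$ centered in it, with $\rho=r/(2K_0+2)$. Stop $W$ on entering $\overline B(\x_i,2\rho)$. Lemma \ref{hit}(i) and \eqref{power} give
\[\omega^\X(E\cap B(\x_i,\rho))\lesssim(\sigma(E)/r^d)^\alpha\,\omega^\X(B(\x_i,r))\]
for $\X\notin B(\x,4r)$. Summing proves the weak-$A_\infty$ property.
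\end{proof}

\section{The proof of Theorem \ref{T3}: sufficiency}\label{s6}

The implication (a)$\Rightarrow$(c) follows from the next proposition, applied to $F=A_\Lambda(\X)\setminus E$.

\begin{proposition}\label{suff}
Let $\Sigma$ be p-UR. Given $\Lambda$ and $\theta_0>0$, there is $c>0$ such that $\omega^\X(F)\ge c$ for every $\X\notin\Sigma$ and every Borel $F\subset A_\Lambda(\X)$ with $\sigma(F)\ge\theta_0\delta(\X)^d$.
\end{proposition}

\begin{proof}
Put $v(\Z)=\omega^\Z(F)$ and $r_0=\delta(\X)/(2\Lambda)$. Choose a carrot $\gamma_\y$ to $\X$ for each $\y\in F$. By Lemma \ref{straight},
\begin{equation}\label{harn}
v(\gamma_\y(\rho))\le C(L)\,v(\gamma_\y(\rho'))\qquad\text{if }2\rho\le\rho'\le L\rho.
\end{equation}
Apply Theorem \ref{corona} with $\eta=10^{-5}\Lambda^{-2}$, and regard each exceptional cube as a regime by itself. Let $N_Q(\y)$ count the tops $R$ with $\y\in R\subset Q$ and $\ell(R)<\ell(Q)$.

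\smallskip
\noindent{\bf Claim.} {\it For each integer $N\ge0$ and each $\theta>0$ there is $c_N(\theta)>0$ with the following property. If $\ell(Q)\le r_0$, and $E\subset F\cap Q$ is Borel with $\sigma(E)\ge\theta\sigma(Q)$ and $N_Q<N$ on $E$, then $v(\gamma_\y(\ell(Q)))\ge c_N(\theta)$ for some $\y\in E$.}
\smallskip

The claim suffices. Some $Q$ with $r_0/4<\ell(Q)\le r_0/2$ has $\sigma(F\cap Q)\gtrsim\sigma(Q)$. Since the tops are Carleson, $N_Q<N$ on half of $F\cap Q$ for a uniform $N$. The claim and \eqref{harn} then give $v(\X)\gtrsim1$.

We use induction on $N$, the case $N=0$ being vacuous. Let $k$ be a large integer depending on $\theta$. Choose $Q'\subset Q$ of size $r=2^{-k}\ell(Q)$ with $\sigma(E\cap Q')\ge\theta\sigma(Q')$. If $Q'$ and $Q$ lie in different regimes, then $N_{Q'}<N-1$ on $E\cap Q'$, and the induction hypothesis and \eqref{harn} finish the step.

So suppose both lie in a regime $S$, with graph $\{z_n=\psi\}$. Put $H(\Z)=z_n-\psi(\pi\Z)$, a $2$-Lipschitz function. For $R\in S$,
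\begin{equation}\label{H}
\begin{aligned}
|H|&\le2\eta\ell(R)&&\text{on }\Delta(\x_R,\ell(R)/\eta),\\
\delta&\le|H|+\eta\ell(R)&&\text{on }B(\x_R,\ell(R)/(4\eta)).
\end{aligned}
\end{equation}
Consequently, for $\y\in F\cap R$ with $R\in S$ and $R\subset Q$,
\begin{equation}\label{side}
|H(\gamma_\y(\rho))|\ge\rho/(2\Lambda)\qquad\text{if }\ell(R)/2\le\rho\le\ell(R).
\end{equation}

\emph{Step 1: the targets.} Let $Q_j$ be the maximal subcubes of $Q'$ not in $S$, and $\ell_j=\ell(Q_j)$. Each $Q_j$ is a top. Call it \emph{heavy} if $\sigma(E\cap Q_j)\ge\theta\sigma(Q_j)/2$. By the induction hypothesis, a heavy cube contains $\y_j\in E$ with
\begin{equation}\label{ind}
v(\gamma_{\y_j}(\ell_j))\ge c_{N-1}(\theta/2).
\end{equation}
By \eqref{side}, $H\circ\gamma_{\y_j}$ has constant sign on $[\ell_j,\ell(Q)]$. Let $E_0=E\cap Q'\setminus\bigcup Q_j$. By \eqref{H}, $H=0$ on $E_0$. We define a compact set $Y$, a function $h$ on it, and a point $\y_*\in Y$.

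\emph{Case 1: $\sigma(E_0)\ge\theta\sigma(Q')/4$.} Let $Y\subset E_0$ be compact with at least half the measure, let $h=0$, and pick any $\y_*\in Y$. Reflecting $z_n$ if necessary, assume $H\circ\gamma_{\y_*}>0$ on $(0,\ell(Q)]$.

\emph{Case 2: otherwise.} The heavy cubes have total measure at least $\theta\sigma(Q')/4$. After a reflection, those with positive sign carry half of it. By Vitali's lemma, select finitely many of these so that the balls $B(\pi\y_j,4\ell_j)$ are disjoint and $\sum\ell_j^d\gtrsim\theta r^d$. The lower bound holds because, if two such balls meet and $\ell_i\le\ell_j$, then $Q_i\subset B(\y_j,C\ell_j)$ by \eqref{H}. Let $Y$ consist of the selected $\y_j$, put $h(\y_j)=\ell_j$, and pick any $\y_*\in Y$.

\emph{Step 2: a graph domain.} Put
\[g(\z)=\min_{\y\in Y}\bigl(\|\z-\pi\y\|+h(\y)\bigr),\qquad B_0=B(\x_{Q'},\ell(Q)/4).\]
Let $\tilde g$ be given by Lemma \ref{reg}. We regard $g$ and $\tilde g$ as functions on $\R^{n+1}$ through $\pi$. We claim that
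\begin{equation}\label{below}
|H|\le32\eta g\qquad\text{on }\Sigma\cap B_0.
\end{equation}
Let $\x\in\Sigma\cap B_0$, let $\y$ attain the minimum in $g(\x)$, and put $a=\|\x-\y\|+h(\y)\le\ell(Q)/2$. We may assume $a>0$. The cube $R\ni\y$ with $2a\le\ell(R)<4a$ belongs to $S$. So $|H(\x)|$ and $|H(\y)|$ are at most $8\eta a$. Hence $a\le2g(\x)+16\eta a$, which gives $a\le4g(\x)$ and \eqref{below}.

Thus $D=\{H>\tilde g\}$ is a regular graph domain with uniform constants, and $D\cap B_0$ does not meet $\Sigma$. Since $H-32\eta g$ is $3$-Lipschitz, we also have
\begin{equation}\label{deltalow}
\delta\ge(H-32\eta g)/3\qquad\text{on }\tfrac12B_0.
\end{equation}

Let $\y\in Y$ and $h(\y)\le\rho\le50r$, with $\rho>0$. Suppose $\Z_1,\Z_2$ satisfy
\[\|\pi\Z_i-\pi\y\|\le3\Lambda\rho,\qquad\frac\rho{100\Lambda}\le H(\Z_i)\le C\rho,\qquad t(\Z_2)-t(\Z_1)\ge\frac{\rho^2}2.\]
Join them by the path that is straight in the coordinates $(\pi,H)$. For large $k$ it lies in $\frac12B_0$, and $g\le7\Lambda\rho$ along it. By \eqref{deltalow}, $\delta\ge\rho/(600\Lambda)$ there. Lemma \ref{straight} gives
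\begin{equation}\label{harn2}
v(\Z_1)\lesssim v(\Z_2).
\end{equation}

\emph{Step 3: conclusion.} In Case 1 let $G=Y\subset\partial D$, so that $v=1$ on $G$. In Case 2 let $G$ be the part of $\partial D$ above the balls $B(\pi\y_j+(0,4\ell_j^2),\ell_j)$, $\y_j\in Y$. By the disjointness in Step 1, $\ell_j\le g\le4\ell_j$ on the $j$th ball. So \eqref{harn2} applies with $\rho=\ell_j$ and $\Z_1=\gamma_{\y_j}(\ell_j)$, and \eqref{ind} gives $v\gtrsim c_{N-1}(\theta/2)$ on $G$.

In both cases $\pi G\subset B(\pi\y_*,3r)$ and $|\pi G|\gtrsim\theta r^d$. Let $\mathbf P$ be as in Theorem \ref{LM}, with $\z=\pi\y_*$. Then $\omega_D^{\mathbf P}(G)\ge c(\theta)$, independently of $k$. Caloric measure of a graph domain is non-degenerate, so Lemma \ref{hit}(ii) applies in $D$. Fix $k$ so large that $W$, started at $\mathbf P$, leaves $B_0$ before leaving $D$ with probability at most $c(\theta)/2$. The strong Markov property gives
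\[v(\mathbf P)\ge\tfrac12c(\theta)\inf_Gv.\]
Finally, \eqref{harn2} with $\rho=50r$ and then \eqref{harn} give
\[v(\mathbf P)\lesssim v(\gamma_{\y_*}(50r))\le C(k)\,v(\gamma_{\y_*}(\ell(Q))).\qedhere\]
\end{proof}

\section{The proof of Theorem \ref{T3}: connectivity}\label{s7}

\begin{proposition}\label{john}
If $\omega$ is ample and $\Sigma$ satisfies the BWGL, then $\Omega$ satisfies the weak local John condition.
\end{proposition}

Fix $\X\in\Omega$. By scaling, assume $1\le\delta(\X)<2$. By Lemma \ref{hit}(ii), there is a uniform $J\ge1$ such that
\begin{equation}\label{stay}
W([0,\tau])\subset B(\X,J)
\end{equation}
with probability at least $9/10$. Let $T_Q$ be the first time that $W$ is in the ball $B_Q$ of \eqref{BQ}.

\begin{lemma}\label{prob}
Let $\B$ be Carleson. There is $K\geq 1$ such that the following holds with probability at least $9/10$. For every $Q\in\B$ that meets $B(\X,2J)$ and has $\ell\le1/16$ and $T_Q<\tau$:
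\begin{enumerate}
\item[(i)] $\|W_s-\x_Q\|\le K\ell$ for $s\in[T_Q,\tau]$;
\item[(ii)] $\|W_s-W_{s'}\|\le\ell$ for $s,s'\in[T_Q,\tau]$ with $|s-s'|\le(\ell/K)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sums run over the cubes of $\B$ that meet $B(\X,2J)$ and have $\ell\le1/16$. Let $\Phi=\sum1_{\Delta(\x_Q,4(K_0+1)\ell)}$. Lemma \ref{carl}(i),(ii) gives $\sigma(\Phi>N)\lesssim e^{-cN}$. By Lemma \ref{hit}(i) and \eqref{power},
\[\sum\PP^\X(T_Q<\tau)\le K_0\int\Phi\,d\omega^\X\le C.\]
It is therefore enough to make the probability of failure for one cube, conditional on $T_Q<\tau$, uniformly small. For (i), use Lemma \ref{hit}(ii) at time $T_Q$. Once (i) holds with a constant $K'\ge4$, we have $\tau-T_Q\le2(K'\ell)^2$. Then (ii) holds with high probability for $K\gg K'$, by scaling and the uniform continuity of Brownian paths on bounded intervals.
\end{proof}

\begin{proof}[Proof of Proposition \ref{john}]
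Apply Lemma \ref{prob} to the cubes that are not $\frac1{10}$-flat, and call the constant $K_1$. Put
\[a=\frac1{64J(K_1+4)},\qquad\ep=\frac{a^2}{1000}.\]
Apply the lemma again to the family $\B$ of cubes that are not $\ep$-flat or have size $1/16$, and call the constant $K$. With probability at least $7/10$, both conclusions and \eqref{stay} hold.

We show that on this event $\y=W_\tau$ belongs to $A_\Lambda(\X)$ for a uniform $\Lambda$. Then $\omega^\X(A_\Lambda(\X))\ge7/10$, and \eqref{power} finishes the proof. Put $w(s)=W_{\tau-s}$ and $r(s)=\|w(s)-\y\|$ for $0<s\le\tau$. Thus $t(w(s))=t(\y)+s$ and $r\le2J$.

\emph{Step 1: pushing away from $\Sigma$.} We apply Lemma \ref{push} with $h=ar$. Suppose a critical $\Z$ satisfies \eqref{near}. Then $Q=Q(\Z)$ is not $\frac1{10}$-flat, $\ell<2ar(s)\le1/16$, and $w(s)\in B_Q$. By Lemma \ref{prob}(i), $r(s)\le(K_1+4)\ell<r(s)$, which is absurd.

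We obtain a path $w^*$ with $w^*(\tau)=\X$. Its distance $r^*=\|w^*-\y\|$ satisfies
\begin{equation}\label{cone}
0.9r\le r^*\le1.1r,\qquad r^*(s)\ge\sqrt s,\qquad\delta(w^*)\ge ar^*/4.
\end{equation}

\emph{Step 2: the time lag.} We modify $w^*$ to a monotone path from $\y$ to $\X$ inside
\[\mathcal K=\bigl\{\Z:\ \delta(\Z)\ge c\|\Z-\y\|,\ \ t(\Z)-t(\y)\ge c\|\Z-\y\|^2\bigr\},\]
for a uniform $c>0$. Let $Q_0,Q_1,\dots$ be the cubes of $\B$ containing $\y$, with sizes $1/16=\ell_0>\ell_1>\cdots$, and let $s_i=\tau-T_{Q_i}$. If the list is finite, append a last term with $\ell_{i+1}=s_{i+1}=0$.

The balls $B_{Q_i}$ are nested and omit $\X$. Hence $s_i$ decreases, $r(s_i)\le5\ell_i$, and $r(s)\ge3\ell_i$ for $s\ge s_i$. Lemma \ref{prob} gives
\begin{gather*}
(\ell_i/K)^2<s_i\le25\ell_i^2,\\
r(s)\le(K+1)\ell_i\ \text{ for }s\le s_i,\qquad r(s)\le\ell_i\ \text{ for }s\le(\ell_i/K)^2.
\end{gather*}
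So $w^*$ already lies in $\mathcal K$ on $[s_0,\tau]$. It also does so on $[s_{i+1},s_i]$ when $\ell_{i+1}\ge\ell_i/(100K)$.

Suppose instead that $\ell_{i+1}<\ell_i/(100K)$, and put $s'=(\ell_i/K)^2>s_{i+1}$. On $[s',s_i]$ the path lies in $\mathcal K$. We replace it on $I=[s_{i+1},s']\setminus\{0\}$, where $2\ell_{i+1}<r^*<2\ell_i$.

For every dyadic $\rho\in(\ell_{i+1},\ell_i)$, the cube of size $\rho$ containing $\y$ is $\ep$-flat. So there is a unit $\nu_\rho$ with
\begin{equation}\label{flaty}
\bigl|\delta(\Z)-|(Z-y)\cdot\nu_\rho|\bigr|\le2\ep\rho\qquad\text{on }B(\y,99\rho).
\end{equation}
Testing at $\y+(\rho\nu_\rho,0)$ gives $|\nu_\rho\cdot\nu_{2\rho}|\ge1-6\ep$. Choose the signs so that $|\nu_\rho-\nu_{2\rho}|\le\sqrt{12\ep}<a/5$.

Call $\rho$ \emph{admissible} for $s\in I$ if $\rho<r^*(s)<4\rho$. Each $s$ has one admissible value or two consecutive ones. For these, \eqref{cone} and \eqref{flaty} show that $\Z=w^*(s)$ satisfies $|(Z-y)\cdot\nu_\rho|\ge ar^*(s)/5$. The sign of $(Z-y)\cdot\nu_\rho$ is therefore independent of the admissible $\rho$, and locally constant in $s$. We may assume it is positive throughout $I$.

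Let $\rho_1$ and $\rho_2$ be admissible for $s_{i+1}$ and $s'$. Then $\rho_1<\rho_2$, $s_{i+1}\approx\rho_1^2$ and $s'\approx\rho_2^2$. More precisely, $s_{i+1}<16\rho_1^2$ and $s'<16\rho_2^2$. Let $m_\rho$ be the median of $s_{i+1}$, $\rho^2$ and $s'$, and put $\Z_\rho=\y+(\rho\nu_\rho,m_\rho)$. Replace $w^*|_I$ by the polygon with vertices
\[w^*(s_{i+1}),\ \Z_{\rho_1},\ \Z_{2\rho_1},\ \dots,\ \Z_{\rho_2},\ w^*(s').\]
If $\ell_{i+1}=0$, omit the first vertex and use all dyadic $\rho\le\rho_2$.

The polygon is monotone. Each edge has a scale $\rho$ such that it lies in $B(\y,20\rho)$, with $(Z-y)\cdot\nu_\rho\ge a\rho/5$ and $t(\Z)-t(\y)\gtrsim\rho^2$ along it. By \eqref{flaty} it lies in $\mathcal K$.

\emph{Step 3: straightening.} Cut the resulting path at the times $t(\y)+4^{-j}\tau$, $j\ge1$, and apply Lemma \ref{straight} to each arc. We get a curve $(\xi(s),t(\y)+s)$ from $\y$ to $\X$ with $|\xi'(s)|\lesssim s^{-1/2}$ and $\delta\gtrsim s^{1/2}$. In the parameter $\rho=\sqrt s$, it is a $\Lambda$-carrot.
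\end{proof}

\section{The proof of Theorem \ref{T3}: rectifiability}\label{s8}

By Propositions \ref{ample}, \ref{suff} and \ref{john}, only the following remains.

\begin{proposition}\label{rect}
If $\Omega$ has interior corkscrews and $\omega$ is ample, then $\Sigma$ satisfies the BWGL and is p-UR.
\end{proposition}

\subsection{From two planes to one}

Call $Q$ \emph{$\ep$-double} if, for some $p$ as in \eqref{flat} and some $g\in[0,\infty]$,
\[\bigl|\delta-\min(|p|,|p+g|)\bigr|\le\ep\ell\qquad\text{on }B(\x_Q,\ell/\ep).\]
For $n\ge2$ the next lemma is a special case of a theorem of Hoffman, Hyde and Mourgoglou \cite[Theorem 1.1]{HHM}. We include a direct proof of this case.

\begin{lemma}\label{two}
Suppose that, for every $\ep>0$, the cubes that are not $\ep$-double form a Carleson family. Then the BWGL holds.
\end{lemma}

\begin{proof}
Let $\theta=\theta(n,M)$ be small and $\ep=10^{-4}\theta$. Call $Q$ \emph{split} if it is $\ep$-double with $\ell/2\le g\le3\ell$, and fix its data $\nu_Q$ and $g$.

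It suffices to show that the split cubes are Carleson. Indeed, let $Q$ be $\ep''$-double but not $\ep'$-flat, where $\ep''\ll\ep\ep'$. Then $\ep'\ell/2<g<200\ell$, and the cube $R\ni\x_Q$ with $g/2<\ell(R)\le g$ is split. Lemma \ref{carl}(i) then applies.

If $\Z$ is critical and $Q(\Z)$ is $\ep$-double, then $Q(\Z)$ is split. Indeed, each nearest point $\y$ satisfies $\delta(\Z)-2\ep\ell\le|p(\Z)-p(\y)|\le\delta(\Z)$. Both signs of $p(\Z)-p(\y)$ must occur, so $|g-2\delta(\Z)|\le6\ep\ell$.

Let $L$ be a line in a time slice, with direction $e$. Suppose $Q$ is split, $L$ meets $B_Q$, and $|e\cdot\nu_Q|\ge\theta$. Let $L$ cross one of the two planes at $\z$, and let $I=L\cap\{|p-p(\z)|\le4\ep\ell\}$. We claim:
\begin{itemize}
\item[$(*)$] $I$ meets $\Sigma$, or meets $B_R$ for a cube $R$ with $\ell(R)\le6\ep\ell$ that is split or not $\ep$-double.
\end{itemize}
Otherwise Lemma \ref{push} applies to $I$ with $h=3\ep\ell$, and it does not move the endpoints. The new path crosses the plane, where $\delta\le\ep\ell<h/2$. This is a contradiction.

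Fix a small dyadic $\rho$ and a cube $Q_0$. Consider the cubes $R$ within $20\ell(Q_0)$ of $Q_0$, with $\rho\le\ell(R)\le\ell(Q_0)$ and $L\cap B_R\ne\emptyset$. Place one \emph{mark} in $L\cap B_R$ if $R$ has size $\rho$, or is not $\ep$-double, or is split with $|e\cdot\nu_R|<\theta$. Let $m(L)$ be the number of such $R$. Let $N(L)$ count the split $Q\subset Q_0$ with $\ell\ge\rho/\ep$, $L\cap B(\x_Q,\ell)\ne\emptyset$ and $|e\cdot\nu_Q|\ge1/2$.

For such a $Q$, iterate $(*)$ from either crossing point. Stop on reaching $\Sigma$, a cube of size at most $\rho$, or a cube that carries a mark. In the first two cases, the current point lies in $B_R$ for a cube $R$ of size $\rho$. The sizes decrease by a factor $6\ep$ at each step, and the step through a cube $R$ moves us at most $11\ell(R)/\theta$. So there is a mark within $\ell/10$ of each of the two crossing points.

At the midpoint of the crossing points, $\ell/5\le\delta\le2\ell$. Assign to $Q$ the first mark at or after the midpoint. If this mark is within $\ell/10$ of the midpoint, then $\delta\approx\ell$ at the mark. Otherwise its distance to the preceding mark is comparable to $\ell$. So each mark is assigned to boundedly many cubes, and $N(L)\le C(n,M)\,m(L)$.

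Integrate over lines against $dt\,de\,d\mathcal H^{n-1}|_{e^\perp}$. The lines that count a given $Q$ have measure comparable to $\ell^d$. The lines meeting $B_R$ have measure $\lesssim\ell(R)^d$, and those with $|e\cdot\nu_R|<\theta$ have measure $\lesssim\theta\ell(R)^d$. Thus the finite quantity
\[A=\sup_{\ell(Q_0)\le1/\rho}\frac1{\sigma(Q_0)}\sum_{Q\subset Q_0\text{ split},\ \ell(Q)\ge\rho}\sigma(Q)\]
satisfies $A\le C(\ep)+C(n,M)\theta A$. Take $\theta$ small and let $\rho\to0$.
\end{proof}

\subsection{The Green function}

Assume the hypotheses of Proposition \ref{rect}. Fix a cube $Q_0$, of size $1$ after scaling. The corkscrew condition gives $\X\in\Omega$ with $\delta(\X)\approx1$ and $\Sigma\cap B(\X,K_0\delta(\X))\subset Q_0$. Write $\omega=\omega^\X$, so that $\omega(Q_0)\ge1/K_0$.

Remove from $Q_0$ the subcubes with $\omega(Q)\le\sigma(Q)/(4K_0\sigma(Q_0))$. Remove also the points where $\sup_rr^{-d}\omega(B(\y,r))>A$. These points have $\sigma$-measure at most $C/A$. For large $A$, \eqref{power} shows that the remainder has $\omega$-measure at least $1/(2K_0)$. By \eqref{power} again, it contains a compact set $F$ with $\sigma(F)\gtrsim1$. We have
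\begin{equation}\label{dens}
\omega(B(\y,r))\approx r^d\qquad(\y\in F,\ 0<r\le1),
\end{equation}
and the upper bound holds for all $r$. Put $f=\dist(\cdot,F)\ge\delta$ and $c_0=\delta(\X)/4$. Let $\mathcal F$ be the family of subcubes of $Q_0$ that meet $F$.

Let $u$ be the Green function with pole $\X$, extended by zero off $\Omega$. It is the density of the occupation measure of $W$ before $\tau$. By It\^o's formula,
\begin{equation}\label{green}
(\partial_t+\Delta_X)u=\omega\qquad\text{in }\R^{n+1}\setminus\{\X\}
\end{equation}
in the sense of distributions. Moreover,
\begin{equation}\label{up}
u\le Cf\qquad\text{where }f<c_0.
\end{equation}
Indeed, let $\y\in F$ and $r<c_0$. By Lemma \ref{hit}(i), $W$ enters $\overline B(\y,3r)$ before $\tau$ with probability $\lesssim r^d$. From the entry point, the heat kernel is $\lesssim r^{-n}$ on $B(\y,2r)$. So $u\lesssim r$ on that ball.

For $K\ge20$ put
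\[a_K(Q)^2=\ell^{-d}\int_{B(\x_Q,K\ell)\cap\{\delta>\ell/K\}}u\,|\nabla^2u|^2.\]

\begin{lemma}\label{square}
The sum of $a_K(Q)^2\sigma(Q)$ over the cubes $Q\in\mathcal F$ with $\ell\le c_0/(8K)$ is at most $C(K)$.
\end{lemma}

\begin{proof}
Constants may depend on $K$. Let $\kappa=1/(2K^2)$. By bounded overlap, it suffices to bound the integral of $u|\nabla^2u|^2$ over
\[\mathcal R=\{\delta\ge\kappa f,\ \rho\le f\le c_0/4\}\]
uniformly in $\rho>0$. Where $\partial_tu=-\Delta_Xu$, direct differentiation gives
\begin{multline*}
2u|\nabla^2u|^2+4u(\Delta_Xu)^2\\
=3\,\partial_t(u|\nabla u|^2)+\operatorname{div}\bigl(4u\,\Delta_Xu\,\nabla u+2u\,\nabla^2u\,\nabla u-|\nabla u|^2\nabla u\bigr).
\end{multline*}
A Whitney partition of unity gives a smooth $\zeta$ with $0\le\zeta\le1$, equal to $1$ on $\mathcal R$, supported in $\{\delta\ge\kappa f/2,\ \rho/2\le f\le c_0/2\}$, and with $f|\nabla\zeta|+f^2|\partial_t\zeta|\lesssim1$. On its support, \eqref{up} and interior estimates give $|\nabla^ju|\lesssim f^{1-j}$.

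Multiply the identity by $\zeta$ and integrate by parts. This bounds the integral over $\mathcal R$ by $C\int1/f$, taken over the three sets
\[\{\rho/2\le f\le\rho\},\qquad\{c_0/4\le f\le c_0/2\},\qquad\{\kappa f/2\le\delta\le\kappa f,\ 0<f\le c_0/2\}.\]
The first two contribute $O(1)$, since $|\{f\le s\}|\lesssim s$ for $s\lesssim1$. For $\Z$ in the third, $\Sigma\cap B(\Z,2\delta(\Z))$ has measure $\gtrsim f(\Z)^d$, and $f\approx f(\Z)$ on it. By Fubini's theorem the third contributes at most
\[C\int_{\Sigma\cap\{0<f\le c_0\}}f(\z)^{-d-1}|B(\z,Cf(\z))|\,d\sigma(\z)\lesssim1.\qedhere\]
\end{proof}

\begin{lemma}\label{comp}
There is $c_2>0$ such that, for every $\ep>0$, the following holds for some $K$. Let $Q\in\mathcal F$ satisfy
\begin{equation}\label{hyp}
\ell\le c_0/(8K),\qquad a_K(Q)\le1/K,\qquad f\le\ell/K\ \text{ on }\Delta(\x_Q,K\ell).
\end{equation}
Then $Q$ is $\ep$-double. If $Q$ is also $1/K$-flat, then \eqref{flat} holds with a function $p$ for which
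\begin{equation}\label{model}
|u-\alpha^+p_+-\alpha^-p_-|\le\ep\ell\qquad\text{on }B(\x_Q,100\ell),
\end{equation}
where $c_2\le\alpha^+\le1/c_2$ and $0\le\alpha^-\le\alpha^+$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $K\to\infty$ and fixed structural constants. Rescale so that $\x_Q=0$ and $\ell=1$, dividing $u$ by $\ell$ and $\omega$ by $\ell^d$.

Along a subsequence, $\delta$ and $f$ converge locally uniformly to the same function $\delta_\infty=\dist(\cdot,\Sigma_\infty)$, with $0\in\Sigma_\infty$. By \eqref{dens}, $\omega$ converges weakly to a measure $\omega_\infty$ with support $\Sigma_\infty$, and $\omega_\infty(B(\x,r))\approx r^d$ for $\x\in\Sigma_\infty$. By \eqref{up} and interior estimates, $u$ converges locally uniformly, and smoothly off $\Sigma_\infty$, to a continuous $u_\infty$ with $0\le u_\infty\le C\delta_\infty$. In the limit,
\[(\partial_t+\Delta_X)u_\infty=\omega_\infty,\qquad\nabla^2u_\infty=0\ \text{ on }\{u_\infty>0\}.\]

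On a component $O$ of $\{u_\infty>0\}$ we thus have $\partial_tu_\infty=0$, and $u_\infty$ is an affine function $L$ of the space variables. By continuity, $O$ is open and closed in $\{L>0\}$, so it equals that set. Since $u_\infty(0)=0$, it is a half-space.

Hence there are at most two components, with parallel boundaries. The equation shows that $\omega_\infty$ is the sum of the Lebesgue measures on these boundaries, weighted by the slopes. So $\Sigma_\infty$ is one plane or two parallel planes. The largest slope among the half-spaces with $0$ on their boundary is comparable to $1$, with constants independent of $\ep$; this fixes $c_2$. Under the additional flatness hypothesis, $\delta_\infty=|p|$ on $B(0,100)$, so only one plane meets that ball. The conclusions therefore hold far along the sequence, a contradiction.
\end{proof}

By Lemmas \ref{square} and \ref{carl}(iv), the cubes of $\mathcal F$ violating \eqref{hyp} have total measure at most $C(K)$. Since $Q_0$ was arbitrary, Lemmas \ref{carl}(iii) and \ref{two} show that \emph{$\Sigma$ satisfies the BWGL}.

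\subsection{The $\beta$-numbers}

Fix $\ep\ll c_2$ and the corresponding $K$. Call $Q\in\mathcal F$ \emph{good} if it satisfies \eqref{hyp} and is $1/K$-flat. The other cubes of $\mathcal F$ have total measure $O(1)$.

Put $b(R)=a_K(R)$ if $R$ is good. Put $b(R)=1$ if $R$ is not good, $\ell(R)\le1$ and $\dist(R,F)\le8\ell(R)$. Otherwise put $b(R)=0$. By Lemma \ref{square}, and by Lemma \ref{carl}(iv) for the cubes that miss $F$,
\begin{equation}\label{bsum}
\sum_Rb(R)^2\sigma(R)\lesssim1.
\end{equation}

For a good cube $Q$, with $\nu$ as in Lemma \ref{comp}, let $L_Q^\pm$ be the first order spatial Taylor polynomial of $u$ at $\Z_Q^\pm=\x_Q\pm(4\ell\nu,0)$. By \eqref{flat}, \eqref{model} and interior estimates,
\begin{equation}\label{taylor}
|\nabla L_Q^\pm\mp\alpha^\pm\nu|\le C\ep,\qquad|L_Q^\pm(x)|\le C\ell\quad\text{for }|x-x_Q|\le4\ell.
\end{equation}

Let $L$ be one of $L_Q^\pm$, and suppose $|\nabla L|\ge c_2/2$. Let $R$ be good, with $\ell(R)=\ell/2$ and $\|\x_R-\x_Q\|\le4\ell$. We claim that one of $L_R^\pm$, say $L'$, satisfies
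\begin{equation}\label{step}
\ell|\nabla L-\nabla L'|+|L(x)-L'(x)|\lesssim b(Q)\ell\qquad\text{for }|x-x_Q|\le4\ell.
\end{equation}
We treat $L=L_Q^+$; the other sign is the same. By \eqref{flat} for $Q$ and for $R$, the function $p$ of $Q$ is at least $\ell$ at one of the points $\Z_R^\pm$. The segment joining that point to $\Z_Q^+$ lies well inside
\[U=\{p>\ell/2\}\cap B(\x_Q,20\ell).\]
On $U$ we have $\delta>\ell/4$, and $u\gtrsim\ell$ by \eqref{model} and \eqref{taylor}. Hence $\int_U|\nabla^2u|^2\lesssim b(Q)^2\ell^{d-1}$. Interior estimates and \eqref{green} give
\[\ell|\nabla^2u|+\ell|\partial_tu|+\ell^2|\nabla\partial_tu|\lesssim b(Q)\]
on the segment. Integrating along it proves \eqref{step}.

Now fix a good $Q$ and $\x\in\Delta(\x_Q,3\ell)$. Let $R_0=Q$, and for $j\ge1$ let $R_j$ be the cube of size $2^{-j}\ell$ containing $\x$. Start with $L_0=L_Q^+$, for which $|\nabla L_0|\ge3c_2/4$. Use \eqref{step} to pass from $L_j$ to $L_{j+1}$ as long as $|\nabla L_j|\ge c_2/2$ and $R_{j+1}$ is good. There are three possibilities.
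\begin{itemize}
\item The process never stops. Then $L_j(x)\to0$ by \eqref{taylor}.
\item It stops at $m$ because $R_{m+1}$ is not good. Then $b(R_{m+1})=1$, so $|L_m(x)|\lesssim2^{-m}\ell\,b(R_{m+1})$.
\item It stops at $m$ because $|\nabla L_m|<c_2/2$. Then $\sum_{j<m}b(R_j)\gtrsim1$ by \eqref{step}, so $|L_m(x)|\lesssim2^{-m}\ell\lesssim\ell\sum_{j<m}2^{-j}b(R_j)$.
\end{itemize}
In every case, summing \eqref{step} yields
\[\dist(\x,\{L_0=0\})\lesssim|L_0(x)|\lesssim\ell\sum_{j\ge0}2^{-j}b(R_j).\]
The plane $\{L_0=0\}$ is parallel to the $t$-axis and does not depend on $\x$. By the Cauchy-Schwarz inequality,
\[\beta(Q)^2\sigma(Q)\lesssim\sum_R\frac{\ell(R)}{\ell(Q)}\,b(R)^2\sigma(R),\]
where $R$ runs over the cubes of size at most $\ell$ that meet $B(\x_Q,3\ell)$. A given $R$ occurs for boundedly many $Q$ of each size. Since $\beta\lesssim1$ for the cubes that are not good, \eqref{bsum} gives
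\[\sum_{Q\in\mathcal F}\beta(Q)^2\sigma(Q)\lesssim1.\]
By Lemma \ref{carl}(iii), $\Sigma$ is p-UR. This proves Proposition \ref{rect} and Theorem \ref{T3}.\qed

\section{Two examples}\label{s9}

The first example shows that the conditions of Proposition \ref{P1} can fail. Let
\[E=\Bigl\{\pm\sum_{k\le m}a_k4^k:\ m\in\mathbb Z,\ a_k\in\{0,3\}\Bigr\},\qquad\Sigma=\R^n\times E.\]
Sets of this type have been used for other purposes; compare \cite{HJ}. The natural measure on $E$ gives mass comparable to $r$ to an interval of radius $r^2$ centered on $E$. So $\Sigma$ is ADR. Each such interval contains two distinct gaps of $E$ of length $\gtrsim r^2$, so $\Sigma$ has two-sided corkscrews. But $|E|=0$, so $\Sigma$ meets every Lip(1,1/2) graph in a null set.

The second example shows that neither separation nor forward thickness is needed. Let $\Sigma=\{x_n=0,\ t\le0\}$ and $\Omega=\R^{n+1}\setminus\Sigma$. The set $\Sigma$ is p-UR and has big projections. Its complement is connected, and it has no points in the future of the origin.

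To check the weak local John condition, take $\X=(x,x_n,t)\in\Omega$, with $x_n\ge0$ by symmetry, and let $\delta=\delta(\X)$. Consider the points $\y=(y',0,t-r^2)$ with $|y'-x|\le\delta$ and $2\delta\le r\le3\delta$. They form a subset of $\Sigma$ of measure comparable to $\delta^d$. The piecewise linear function $\xi$ with $\xi(0)=(y',0)$, $\xi(r/2)=(x,\delta)$ and $\xi(r)=(x,x_n)$ defines a carrot from $\y$ to $\X$ with an absolute constant. Thus Theorems \ref{T1}, \ref{T2} and \ref{T3} all apply.

\end{document}
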